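\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\bk}{\mathbf k}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathrm{res}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\title[Loss of determinism for NLS on the ball]{Loss of determinism beyond the probabilistic scaling for NLS on the ball}
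\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Gibbs dynamics of a defocusing, energy-subcritical Schr\"odinger equation can fail to be deterministic. The model is the radial Wick-ordered quintic equation with weight $|x|^b$ on the three-dimensional ball. For $b$ slightly below the probabilistically critical value $1/2$, a vanishing thermal noise selects stationary solutions of the noiseless equation whose law, given the initial datum, has no atom. Thus almost every datum has uncountably many solutions. High modes forget the past instantly, while for $b>1/2$ they do not. The proof combines a normal form for the generator with the explosion of a branching process from wave kinetic theory.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider the equation
\begin{equation}\label{NLS}\tag{NLS}
(i\partial_t+\Delta)u=|x|^b\,\wick{|u|^4u},\qquad \wick{|u|^4u}=(|u|^4-6\sigma|u|^2+6\sigma^2)u,
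\end{equation}
for radial functions on the ball $\mathbf B\subset\R^3$ of radius $\pi$ that vanish on the boundary. Here $0<b<1$, and $\sigma(x)=(\pi-|x|)/(4\pi^2|x|)$ is the variance of the radial free field. The equation is defocusing, and it is energy-subcritical in the radial class.

Since Bourgain's work \cite{Bou96}, invariant Gibbs measures have served to construct global flows. For the radial cubic equation on $\mathbf B$, global Gibbs dynamics were obtained by Bourgain and Bulut \cite{BB14}. When no local theory is available, compactness still yields stationary weak solutions \cite{BTT18}, but it does not tell whether they are determined by their initial data. The probabilistic scaling of Deng, Nahmod and Yue \cite{DNY24,DNY22} predicts where perturbation theory stops. However, Burq, Camps, Sun and Tzvetkov \cite{BCST26} recently solved the cubic equation on $\mathbf B$ beyond this prediction, and they proposed a second threshold.

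One would like to know whether such a threshold limits only the methods, or whether the flow itself is lost there. We prove for \eqref{NLS} that determinism is lost immediately beyond it.

\subsection{Statement of the main result}
Let $\mathbf e_n(x)=\sin(n|x|)/(\sqrt2\pi|x|)$, $n\geq1$, be the radial eigenfunctions, and write $u=\sum n^{-1}g_n(u)\mathbf e_n$. Under the Gaussian measure $\mu$ the $g_n$ are independent standard complex Gaussians. Put
\[
V(u)=\frac13\int_{\mathbf B}|x|^b\,\wick{|u|^6}\,dx,\qquad d\rho=Z^{-1}e^{-V}d\mu .
\]
Let $\Pi_N$ be the projector on the first $N$ modes, with $N$ dyadic. Define $V_{\le N}$ and $\rho_N$ in the same way from $\Pi_Nu$, Wick-ordered with its own variance. These potentials have mean zero and are bounded below by $-C\int|x|^b\sigma^3>-\infty$. Hence
\begin{equation}\label{density}
\rho_N\le C\mu,\qquad \rho_N\to\rho\ \text{ in total variation}.
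\end{equation}
We couple the Galerkin approximation to a weak heat bath:
\begin{equation}\label{SDE}
du_N=(i+\nu)\big[\Delta u_N-\Pi_N(|x|^b\wick{|u_N|^4u_N})\big]dt+\sqrt{2\nu}\sum_{n\le N}\mathbf e_n\,d\beta_n .
\end{equation}
The $\beta_n$ are independent complex Brownian motions with $\E|\beta_n(t)|^2=t$. We draw $u_N(0)$ from the projection of $\rho_N$, so that $u_N$ is stationary.

A \emph{weak solution} of \eqref{NLS} is a function $u\in C([0,\infty);H^s)$, for all $s<1/2$, such that $\int|x|^b|u|^6dx$ is locally integrable in time and \eqref{NLS} holds when tested against each $\mathbf e_n$. Its nonlinearity is an integrable function on bounded time intervals.

\begin{theorem}\label{main}
There is $b_0<1/2$ such that the following holds for $b_0<b<1/2$ and $\nu=N^{-1-2b}$. The laws of $u_N$ are tight on $C([0,\infty);H^s)$, $s<1/2$. Every limit point $u$ is a stationary process with marginal $\rho$, its paths are weak solutions of \eqref{NLS}, and:
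\begin{enumerate}
\item if $0\le t_0<t$, then $\E[g_n(u(t))\mid u|_{[0,t_0]}]\to0$ in $L^2$ as $n\to\infty$;
\item for $\rho$-almost every $\phi$ and every $T>0$, the law of $u|_{[0,T]}$ conditioned on $u(0)=\phi$ has no atom.
\end{enumerate}
In particular, $\rho$-almost every datum has uncountably many global weak solutions.
\end{theorem}

\subsubsection{Probabilistic scaling}
The following heuristic locates the threshold. A wave of frequency $n$ returns to the origin about $n$ times per unit time, and each passage changes it by a relative amount $n^{-b}$. Coherent changes add up to $n^{1-b}$, and incoherent ones to $n^{1/2-b}$.

For the cubic equation with data $\sum n^{-\alpha}g_n\mathbf e_n$, the same count holds with $b$ replaced by $2\alpha-1$. The coherent part is a phase, critical at $\alpha=1$. It is gauged away in \cite{BCST26}, which gives local solutions for $\alpha>17/18$. The incoherent part is critical at $\alpha=3/4$, the threshold proposed there.

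In \eqref{NLS} the Wick ordering removes the coherent part. The critical value is thus $b=1/2$, the counterpart of $\alpha=3/4$. The mode $n$ is renewed at the rate $n^\gamma$, where
\[
\gamma:=1-2b .
\]

\subsubsection{Earlier work}
Lorenz \cite{Lor69} predicted that errors at arbitrarily small scales can reach the large scales in bounded time. This is now called spontaneous stochasticity. It has been proved in designed multi-scale systems \cite{MR21}, studied for thermal noise in turbulence \cite{BMEG24}, and related to wave collapse \cite{Ruf26}.

For dispersive equations, the ill-posedness results surveyed by Oh and Tzvetkov \cite{OT26} come from a divergent variance and concern data of vanishing amplitude. Christ's non-uniqueness theorem \cite{Chr05} concerns generalized solutions of negative regularity. We know of no earlier proof that the Gibbs dynamics of a Schr\"odinger equation can be non-deterministic.

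\subsection{Overview of the main ingredients}
Let $P_t$ be the Markov semigroup of \eqref{SDE} and $\cL$ its generator. Then $P_tg_n$ is the best prediction of $g_n(u_N(t))$ from $u_N(0)$. Since $P_t$ is a contraction on $L^2(\rho_N)$, it is enough to solve the linear equation $\partial_tf=\cL f$ approximately.

\subsubsection{The normal form}
We conjugate $\cL$, up to errors that are bounded uniformly in $N$, to an operator which splits one mode into five nearly resonant modes, or merges five into one. The conjugation proceeds one dyadic scale at a time, starting from the highest.

\subsubsection{The branching ansatz}
The approximate solution is a sum of Wick monomials indexed by trees. Its squared norm is controlled by the survival probability of a branching process. A particle of frequency $n$ splits at a rate of order $n^\gamma$, and the noise kills the whole tree when a particle comes near $N$. For $\gamma>0$ the cascade reaches $N$ in a time independent of $N$. Moreover the size of the surviving trees has exponential tails, which allows us to sum the errors.

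Approximate solutions in Wiener chaos with a self-consistent damping were used for stochastic Burgers equations in \cite{CGT24}. Kinetic damping for NLS was derived in weakly nonlinear limits in \cite{LS11,DH23}. The link between uniqueness and explosion of cascades goes back to \cite{LJS97}; see also \cite{DPTW21}.

\subsubsection{Quantitative statement}

\begin{theorem}\label{quant}
\textup{(i)} There is $\gamma_0>0$ such that, if $0<\gamma\le\gamma_0$ and $\eps>0$, then for some $C=C(\gamma,\eps)$
\[
\|P_tg_n\|_{L^2(\rho_N)}\le\eps\quad\text{whenever}\quad C\le n\le N,\quad t\ge Cn^{-\gamma},\quad N^{\gamma-2}\le\nu\le N^{\gamma_0-2}.
\]
\textup{(ii)} If $1/2<b<1$, there are $\gamma_0,c,C>0$ such that
\[
\|P_tg_n-e^{-(i+\nu)n^2t}g_n\|_{L^2(\rho_N)}\le Ct^c\quad\text{whenever}\quad n\le N,\quad 0\le\nu\le N^{\gamma_0-2}.
\]
\end{theorem}

\subsection{Further remarks}

\begin{remark}[Scope]
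Theorem \ref{quant} shows that $b=1/2$ is the exact threshold for the instantaneous loss of memory. We do not prove uniqueness for $b>1/2$, nor divergence of the noiseless Galerkin scheme for $b<1/2$. We also do not settle the conjecture of \cite{BCST26} for the cubic equation. We use the quintic power and the Wick ordering because the resonances are then described by a quadratic form in five variables, to which the classical circle method applies.
\end{remark}

\begin{remark}[The Liouville operator]
In Theorem \ref{main}, the Liouville operator of \eqref{NLS} is not essentially skew-adjoint on smooth cylindrical functions in $L^2(\rho)$. Otherwise $F\mapsto\E[F(u(t))\mid u(0)]$ would be the unitary group that it generates, contradicting (1).
\end{remark}

\subsection{Organization of the article}
Section \ref{setup} reduces both theorems to two propositions. Section \ref{counting} contains the counting estimates. The normal form is constructed in Section \ref{NF}, and the approximate solution in Section \ref{trees}.

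\section{Functional setup and proof of the main theorems}\label{setup}

\subsection{Hamiltonians and operators}
A \emph{label} is an integer $n$ with $1\le|n|\le N$. It has \emph{frequency} $|n|$ and \emph{energy} $\omega(n)=n|n|$. The energy of a tuple is the sum of the energies. Put
\[
g_{-n}=\overline{g_n},\qquad a_n=\partial/\partial g_n,\qquad a_n^*=g_n-a_{-n},\qquad \cQ_{\le K}=\sum_{|n|\le K}\operatorname{sgn}(n)\,a_n^*a_n .
\]
For tuples, $a_{\vec n}$ and $a^*_{\vec n}$ denote products, and $\wick{g_{\vec n}}=a^*_{\vec n}1$. All our operators commute with the charge $\cQ_{\le N}$, and we apply them to functions of charge one.

A \emph{Hamiltonian} is a polynomial $G=\sum G_{\vec n}\wick{g_{\vec n}}$ with symmetric coefficients, in which each monomial has as many positive as negative labels. We call the labels of a monomial its \emph{legs}, and write $M_1\ge M_2\ge\dots$ for their frequencies. Its \emph{strength} is $|G_{\vec n}|\prod|n_i|^{1/2}$. The Liouville operator of $G$ is
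\begin{equation}\label{LG}
\cL_G=-i\sum_n\omega(n)(a_{-n}G)a_n=-i\sum_{\vec n}G_{\vec n}\sum_{I}\omega(-\vec n_I)\,a^*_{\vec n_{I^c}}a_{-\vec n_I},
\end{equation}
where $I$ runs over the subsets of legs. We put $\{G,G'\}=\cL_GG'$, so that $[\cL_G,\cL_{G'}]=\cL_{\{G,G'\}}$. With $H_0=\sum_{n>0}|g_n|^2$ and $\cL_0=\cL_{H_0}=-i\sum\omega(n)a_n^*a_n$, the generator is
\begin{equation}\label{generator}
\cL=\cL_0+\cL_{V_{\le N}}-\nu\sum n^2a_n^*a_n-\nu\sum n^2(a_{-n}V_{\le N})a_n .
\end{equation}

Let $X=\sum X(\mathbf p,\mathbf q)a^*_{\mathbf p}a_{\mathbf q}$ have order $d$, meaning that the tuples have length at most $d$. Let $|X|$ be the sum, over the possible lengths, of the $\ell^2\to\ell^2$ norms of the matrices $|X(\mathbf p,\mathbf q)|$. Wick's theorem gives, with constants depending only on the orders,
\begin{equation}\label{algebra}
|XY|\lesssim|X|\,|Y|,\qquad \|XF_m\|_{L^2(\mu)}\lesssim|X|(m+1)^d\|F_m\|_{L^2(\mu)} .
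\end{equation}
Here $F_m$ is the component of $F$ in the $m$-th Wiener chaos. The \emph{modulation} of an entry is $\omega(\mathbf p)-\omega(\mathbf q)$. Let $X^m$ be the part of modulation $m$, so that $[\cL_0,X^m]=-imX^m$, and let $X^{\le W}=\sum_{|m|\le W}X^m$. Finally, set
\[
[X]=\sup_{W\ge1}W^{-1/2}|X^{\le W}|,\qquad \la X\ra=\sup_m|X^m|,\qquad \|F\|_\zeta^2=\sum_m\zeta^{m-1}\|F_m\|^2_{L^2(\mu)} .
\]

\subsection{Eigenfunction estimates}
Up to a positive constant, the non-zero coefficients of $V$ are
\[
V_{\vec n}=\frac1{M_1\cdots M_6}\int_0^\pi r^{b-4}\prod_{i=1}^6\sin(M_ir)\,dr .
\]
Let $v$ be the function of six positive reals obtained by integrating up to $\infty$ instead. It is homogeneous of degree $-3-b$.

\begin{lemma}\label{coeff}
Both $|V_{\vec n}|$ and $|v|$ are $\lesssim M_1^{-2}M_3^{-1}M_4^{-b}$. Hence the strength of $V$ is
\begin{equation}\label{strength}
\lesssim M_4^{\gamma/2}M_1^{-1}(M_5M_6/M_3)^{1/2}\le M_4^{\gamma/2}M_6^{1/2}/M_1 .
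\end{equation}
\end{lemma}

\begin{proof}
Integrate $\sin(M_1r)$ by parts; there is no boundary term. The derivative of the other factors is $\lesssim M_2r^{b-4}\prod_{i\ge3}\min(M_ir,1)\le M_2M_5M_6r^{b-2}\min(M_4r,1)$. Its integral is $\lesssim M_2M_4^{1-b}M_5M_6$.
\end{proof}

\subsection{Parameters and the main estimates}
We choose, in this order, a large absolute constant $C_*$, a small $\delta>0$, and a much smaller $\gamma_0>0$. We put
\[
\theta=C_*\delta,\qquad w=C_*^2\delta,
\]
and always assume $\gamma\le\gamma_0$ and $\nu\le N^{\gamma_0-2}$. In particular $\nu n^2\le|n|^{\gamma_0}$. In the exponents $C\theta$ and $Cw$, the constant $C$ is absolute and independent of $C_*$. No constant depends on $N$ or $\nu$.

Fix smooth functions $\chi_0,\varphi_0$ with values in $[0,1]$. We take $\chi_0=0$ on $[0,1]$ and $\chi_0=1$ on $[2,\infty)$, while $\varphi_0$ is even, equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For a monomial of $V$, set
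\[
\chi=\chi_0(M_6/M_1^{1-\theta}),\qquad\varphi=\varphi_0(\omega(\vec n)/M_1^w),\qquad V^\flat=\chi\varphi V .
\]
When $\gamma<0$ we require $\theta\le|\gamma|$ and take $\chi=0$ instead.

For a label $n$ and a set $\bk$ of five labels, let $h_{n\bk}=720\,\omega(n)V^\flat_{-n,\bk}$ if the six frequencies are distinct, and $h_{n\bk}=0$ otherwise. Define
\[
\cA=-i\sum_{n,\bk}h_{n\bk}a^*_\bk a_n,\qquad \cL_\eff=-\sum_n\big(i\omega(n)-i\bar d_n+\nu n^2\big)a_n^*a_n+\cA-\cA^* .
\]
The frequency shift $\bar d$ is constructed in Section \ref{NF}. It vanishes if $\gamma<0$. It is an odd real function of the real variable $n$, and
\begin{equation}\label{shift}
|\bar d_n|\lesssim|n|^\theta,\qquad|n\,\partial_n\bar d_n|\lesssim|n|^w .
\end{equation}

\begin{proposition}[Normal form]\label{propA}
For every large dyadic $K_0$ there is an operator $\cT$ such that, for $\zeta>1$ and $F$ of charge one,
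\[
\|(\cT-1)F\|_{L^2(\mu)}\le C_\zeta K_0^{-c}\|F\|_\zeta,\qquad\|(\cL\cT-\cT\cL_\eff)F\|_{L^2(\mu)}\le C_\zeta K_0^C\|F\|_\zeta .
\]
\end{proposition}

\begin{proposition}[Approximate solution]\label{propB}
Let $\gamma>0$ and $\nu\ge N^{\gamma-2}$. There are $\zeta>1$, $T>0$ and functions $f_n(t)$ of charge one, with $f_n(0)=g_n$ and $\sup_{t\le T}\|f_n(t)\|_\zeta<\infty$, such that
\[
\int_0^t\|(\partial_s-\cL_\eff)f_n(s)\|_\zeta\,ds\lesssim t+n^{-w/2}\qquad(t\le T).
\]
For every $\eps>0$ there is $C_\eps$ such that $\|f_n(C_\eps n^{-\gamma})\|_\zeta\le\eps$ for all large $n\le N$.
\end{proposition}

\subsection{Proof of the theorems assuming the main estimates}

\begin{proof}[Proof of Theorem \ref{quant}]
It\^o's formula gives
\[
P_t\cT f(0)-\cT f(t)=\int_0^tP_{t-s}(\cL\cT-\cT\partial_s)f(s)\,ds .
\]
For $f=f_n$ this follows by truncating the chaos expansion, since for fixed $N$ all the operators have finite order. By \eqref{density} and the two propositions,
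\[
\|P_tg_n\|_{L^2(\rho_N)}\lesssim K_0^{-c}+\|f_n(t)\|_\zeta+K_0^C(t+n^{-w/2}).
\]
Choose $K_0$ large, $t=C_\eps n^{-\gamma}$, and then $n$ large. The left side is non-increasing in $t$, so (i) follows.

If $\gamma<0$, then $f=e^{-(i+\nu)n^2t}g_n$ solves $\partial_tf=\cL_\eff f$. The error in (ii) is therefore $\lesssim K_0^{-c}+K_0^Ct$, and we optimize in $K_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By stationarity, \eqref{density} and hypercontractivity,
\[
\|g_n(u_N(t))-g_n(u_N(t'))\|_{L^p}\le C_p\min(1,n^2|t-t'|^{1/2}).
\]
Tightness follows by interpolation and Kolmogorov's criterion. Also $a_{-n}V_{\le M}\to a_{-n}V$ in $L^2(\mu)$. So in the equation for $g_n(u_N)$ we may replace $V_{\le N}$ by $V_{\le M}$, let $N\to\infty$, and then let $M\to\infty$. The limit is a weak solution.

By the Markov property, $|\E[g_n(u_N(t))\Phi(u_N)]|\le\|P_{t-t_0}g_n\|\,\|\Phi(u_N)\|_{L^2}$ for every bounded continuous function $\Phi$ of the path on $[0,t_0]$. Passing to the limit and using Theorem \ref{quant}(i) gives (1).

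It suffices to prove (2) for each fixed $T$. Let $p$ be the probability that $u|_{[0,T]}$ is an atom of its conditional law given $u(0)$. Take $t_j\uparrow T$. Let $A_j$ be the event that the law of $u(T)$ given $u|_{[0,t_j]}$ has an atom of mass at least $1-\eps$. The sets of paths agreeing with a given atom on $[0,t_j]$ decrease to that atom. Hence $\liminf\PP(A_j)\ge p$.

Let $g=g_n(u(T))$, and let $g'$ be a conditionally independent copy given $u|_{[0,t_j]}$. On $A_j$ they differ with probability at most $2\eps$. Since $g$ has a bounded density and a bounded fourth moment,
\[
c\,\PP(A_j)^2\le\E[\mathbf 1_{A_j}|g|^2]\le\tfrac12\E[\mathbf 1_{A_j}|g-g'|^2]+\big\|\E[g\mid u|_{[0,t_j]}]\big\|_{L^2}^2\le C\eps^{1/2}+o(1)
\]
as $n\to\infty$. Letting $\eps\to0$ gives $p=0$.
\end{proof}

\section{Counting and operator estimates}\label{counting}

In this section and the next, $K$ is a large dyadic number, and the frequencies are bounded by a fixed power of $K$. We write $x\lessapprox y$ for $x\le CK^{C\gamma_0}y$, where $C$ may depend on $\delta$. This absorbs logarithms, divisor bounds and the factor $M_4^{\gamma/2}$ in \eqref{strength}. We may therefore fix the signs and dyadic ranges of all legs. We denote by $\mathbf P$ and $\mathbf E$ the uniform probability and expectation on these ranges.

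\subsection{Counting estimates}

\begin{lemma}\label{conc}
Let $\omega$ be the energy of a group of legs of sizes $L_1\ge L_2\ge\cdots$. Then:
\begin{enumerate}
\item[(a)] $\mathbf P(\omega\in I)\lesssim L_1^{-1}+|I|L_1^{-2}$ for every interval $I$;
\item[(b)] $\mathbf P(\omega=E)\lessapprox\big(L_1\min(L_2,|E|^{1/2})\big)^{-1}$ if there are at least two legs and $E\ne0$;
\item[(c)] $\mathbf P(\omega=E)\lessapprox(L_1L_3)^{-1}$ if there are at least three legs.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), fix all legs but the first. For (b) and (c), the equation $\omega(n_1)+\omega(n_2)=E'$ has $O(|E'|^\eps)$ solutions if $E'\ne0$, by the divisor bound. If $E'=0$ then $n_2=-n_1$, which has probability $\lesssim1/L_1$. The other legs then have energy $E$, and by (a) this has probability $\lesssim\min(L_3^{-1},|E|^{-1/2})$.
\end{proof}

The same argument shows that the number of $j$-tuples of size at most $L$ with a given energy is
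\begin{equation}\label{count}
O(L^{j-2+\eps}),\quad\text{if $j\ge3$, or if $j=2$ and the two frequencies are distinct.}
\end{equation}

Let $Q(k)=k_1^2+k_2^2+k_3^2-k_4^2-k_5^2$. Its singular series is $\mathfrak S(E)=\sum_{r\in\mathbb Q/\Z}c_re^{2\pi irE}$, where $c_0=1$ and $|c_r|\lesssim q^{-5/2}$ if $r$ has denominator $q$. It is non-negative, being a limit of densities of solutions of congruences. Extending $c_r$ periodically to $\mathbb Q$, we have
\begin{equation}\label{singular}
\sum_{0<|r|\le\tau}|c_r|\lesssim\tau,\qquad\sum_{E_0<E\le E_0+H}\mathfrak S(E)=H+O(1).
\end{equation}

\begin{lemma}\label{circle}
Let $\mathcal B\subset[0,L]^5$ be a box and $|\Phi|+L|\nabla\Phi|\le1$. Put $J(E)=\int_{\mathcal B}\Phi\,\delta_0(Q-E)$. There is an absolute $c>0$ such that
\[
\sum_{k\in\mathcal B\cap\Z^5,\ Q(k)=E}\Phi(k)=\mathfrak S(E)J(E)+O(L^{3-c}),\qquad|J(E)-J(E')|\lesssim L^3\Big(\frac{|E-E'|}{L^2}\Big)^c .
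\]
Moreover $|J(E)|$ is at most $CL^2$ times the shortest side of $\mathcal B$.
\end{lemma}

\begin{proof}
For $\Phi=1$ this is the classical circle method \cite[Chapter 2]{Vau97}. Take the major arcs $q\le L^\eta$, $|\alpha-a/q|\le L^{\eta-2}$, with $\eta$ small. On the minor arcs, one quadratic Weyl sum is $O(L^{1-\eta/2+\eps})$, and the fourth moments of the others are $O(L^{2+\eps})$. On the major arcs, each Weyl sum is, up to $O(L^{2\eta})$, a normalized Gauss sum of size $O(q^{-1/2})$ times an integral of size $O(\min(L,|\alpha-a/q|^{-1/2}))$. Completing the series and the integral gives the formula.

The same bound on the integrals gives $|J'|\lesssim L$. Bounding one of them by the length of its interval gives the last assertion. For general $\Phi$, cut $\mathcal B$ into boxes of side $\kappa L$, freeze $\Phi$ on each, and optimize in $\kappa$.
\end{proof}

\subsection{Operator estimates}
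Each subset $I$ in \eqref{LG} splits the legs into an annihilated side and a created side, with energies $E_{\rm in}$ and $E_{\rm out}$. The matrix of $\cL_G^m$ is block diagonal in $E_{\rm in}$. Bounding each block by its Hilbert--Schmidt norm, and writing $s$ for the strength, we get
\begin{equation}\label{HS}
|\cL_G^m|^2\lesssim\max_I\,\sup_E\,E^2\,\mathbf E\big[s^2\,\mathbf 1_{E_{\rm in}=E,\ E_{\rm out}=E+m}\big].
\end{equation}
The same holds for $\cL_G^{\le W}$, with both energies in a common interval of length $3W$.

\begin{lemma}\label{op}
Let $G$ have strength at most $s$, and set $M_3=1$ if $G$ is quadratic. Then
\begin{align}
|\cL_G^{\le W}|^2&\lessapprox s^2(M_1+W)^2\min(1,W/M_3),\label{op1}\\
|\cL_G^m|^2&\lessapprox s^2M_1^2/M_3\qquad\text{for }|m|\lesssim M_1.\label{op2}
\end{align}
\end{lemma}

\begin{proof}
If the interval lies in $[-CW,CW]$, the bound $s^2W^2$ suffices for \eqref{op1}. Otherwise both energies have size $E\gg W$. Then $E\lesssim M_1^2$, and each side has a leg $\gtrsim E^{1/2}$. One side contains two legs $\ge M_3$, and for it $E\,\mathbf P\lessapprox WM_1/M_3$ by Lemma \ref{conc}(b). For either side $E\,\mathbf P\lesssim M_1+W$ by (a). This proves \eqref{op1}.

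The same argument with $W=1$ gives \eqref{op2} when $|E|\gg M_1$. When $|E|\lesssim M_1$, apply (a) to the side of the largest leg.
\end{proof}

Let $V_K$ be the part of $V$ with $K/2<M_1\le K$.

\begin{lemma}\label{far}
Suppose that $G$ is dominated coefficientwise by $V_K$ and supported in $|\omega(\vec n)|\le K$. Then $[\cL_G]+\la\cL_G\ra\lessapprox1$. If moreover $M_3>K^\theta$ and $M_6\le2K^{1-\theta}$ on its support, then $\la\cL_G\ra\lessapprox K^{-\theta/4}$. If $\gamma<0$, the condition on $M_6$ is not needed.
\end{lemma}

\begin{proof}
By \eqref{strength} and Lemma \ref{op}, we have $[\cL_G]\lessapprox1$ and $\la\cL_G\ra^2\lessapprox M_4^\gamma M_6/M_3$. This leaves only the case $K^\theta<M_3\le K^{1-\theta/2}$, in which $M_2\sim K$. We show that then $\la\cL_G\ra^2\lessapprox1/M_3+M_3/K$.

If the two largest legs are on the same side, the proof of \eqref{op2} gives the bound $s^2K\lessapprox M_6/K$. Otherwise we use $s^2E^2\lessapprox K^2M_5M_6/M_3$ in \eqref{HS}.

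If each side has two of the four smaller legs, Lemma \ref{conc}(c) bounds the probability by $(K^2M_5M_6)^{-1}$. If not, one side has at least three smaller legs, of sizes $L_1\ge L_2\ge L_3$. Its large leg then takes $O(1+L_1^2/K)$ values. By (c) and (a), the probability is $\lessapprox K^{-2}(1+L_1^2/K)/(L_1L_3)$. Both bounds suffice.
\end{proof}

\section{The normal form: proof of Proposition \ref{propA}}\label{NF}

\subsection{Reduction to one scale}
Define
\begin{equation}\label{dnK}
d_{n,K}=4320\sum_{\bk}\chi^2(1-\varphi^2)(V_K)_{-n,\bk}^2\frac{\omega(n)\omega(\bk)}{\omega(\bk)-\omega(n)},\qquad\mathcal D_K=i\sum_nd_{n,K}a_n^*a_n ,
\end{equation}
where the sum is over ordered $5$-tuples. For a fixed value of $\omega(\bk)$, Lemma \ref{conc}(c) and \eqref{strength} give $\sum(V_K)_{-n,\bk}^2|\omega(n)\omega(\bk)|\lessapprox1$. Hence $|d_{n,K}|\lessapprox1$.

The low modes rotate all the high modes by a common phase, and we must carry this gauge term along. Let
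\[
\cV_K=\frac3\pi\int_0^\pi r^b\,\wick{|\Pi_{K^\theta}u|^4}\,dr,
\]
which we also view as a multiplication operator. We set
\begin{align*}
\mathcal Y_K&=-\nu\sum n^2a_n^*a_n+\sum_{K<M\le N}(\cL_{V^\flat_M}+\mathcal D_M),\\
\cL^{(K)}&=\cL_0+\cL_{V_{\le K}}+\mathcal Y_K-i\cV_K(1-\cQ_{\le K}).
\end{align*}

\begin{proposition}\label{onescale}
For large $K\le N$ there is an operator $U_K$, of order bounded independently of $K$, such that
\[
|U_K|+\big|\cL^{(K)}(1+U_K)-(1+U_K)\cL^{(K/2)}\big|\le K^{-\delta/6}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{propA}]
We first construct $\bar d$. Let $d_n=\sum_Kd_{n,K}$ with $n>0$, and group the terms of \eqref{dnK} by $m=\omega(\bk)-n^2$. All frequencies are $n^{1+O(\theta)}$, so Lemma \ref{circle} gives
\[
d_n=\sum_{n^w\le|m|\le n^3}m^{-1}\mathfrak S(n^2+m)J(n,m)+O(1),\qquad|J(n,m)|\lesssim n^{C\theta}.
\]
The integral $J(n,m)$ changes by $O(n^{C\theta-cw})$ when $m$ moves by $n^{w/2}$ or $n$ moves by $n^{1-w}$. By \eqref{singular} we may thus replace $\mathfrak S$ by $1$. It follows that $|d_n-d_{n'}|\lesssim1$ for $|n-n'|\le n^{1-w}$. Piecewise linear interpolation gives a function $\bar d=d+O(1)$ satisfying \eqref{shift}.

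Next we claim that $|\cL_{V^\flat}-\cA+\cA^*|\lesssim1$. The operator $\cL_{V_K^\flat}$ has $O(K^w)$ modulations. For each of them, \eqref{HS}, Lemma \ref{conc} and \eqref{count} bound the following by $K^{-1/2+C\theta}$:
\begin{itemize}
\item the terms with at least two legs on each side, or with an empty side;
\item the terms in which two frequencies coincide;
\item the error made by replacing $E_{\rm in}$ with $E_{\rm out}$ in \eqref{LG} when five legs are annihilated.
\end{itemize}
What remains is $\cA-\cA^*$. Hence $|\cL^{(K_0)}-\cL_\eff|\le K_0^C$.

By \eqref{strength}, the last term of \eqref{generator} has bounded norm. Thus $\cL=\cL^{(N)}+O(1)$ on functions of charge one. If $N\le K_0$ we take $\cT=1$. Otherwise we take
\[
\cT=(1+U_N)(1+U_{N/2})\cdots(1+U_{2K_0}).
\]
Expand the product and use \eqref{algebra}. On the $m$-th chaos, the norm of $\cT-1$ is at most
\[
\sum_{j\ge1}C^j(m+dj)^{dj}K_0^{-cj}2^{-cj(j-1)/2}\lesssim K_0^{-c}e^{C\log^2(m+2)},
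\]
where $d$ bounds the orders. This gives the first estimate. The second follows from the same expansion, after telescoping $\cL^{(N)}\cT-\cT\cL^{(K_0)}$.
\end{proof}

\subsection{Proof of Proposition \ref{onescale}}
Put $W_0=K^\delta$ and $j_*=\lceil40/\delta\rceil$. Call an operator \emph{negligible} if it is a bounded sum of operators $E$, each of which satisfies
\begin{equation}\label{negl}
|E|\le K^{-\delta/5},\quad\text{or}\quad[E]\le K^{-\theta/5},\quad\text{or}\quad\big([E]\le K^{3\delta}\text{ and }\la E\ra\le K^{-\theta/5}\big).
\end{equation}

The monomials of $V^\flat$ satisfy $M_1\le M_6^{1+2\theta}$, and the other terms of $\mathcal Y_K$ are diagonal. So a commutator with $\mathcal Y_K$ raises the largest frequency at most to the power $1+2\theta$. We start from frequencies at most $K$ and take at most $j_*+2$ such commutators. Therefore the terms of $\mathcal Y_K$ with a frequency above $K^{\exp(100C_*)}$ commute with everything that we construct, and we delete them. Since $\delta$ is small, the remaining terms have modulations at most $K$.

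\medskip\noindent\textbf{Step 1: the gauge term.}
Split $V_K=V^{\rm ph}+V^\sharp$. Here $V^{\rm ph}$ consists of the monomials with $M_3\le K^\theta$ whose two largest legs are $n$ and $-n$. Since $\mathbf e_n^2=(1-\cos2nr)/(4\pi^2r^2)$, an integration by parts gives
\[
\cL_{V^{\rm ph}}=-i\cV_K(\cQ_{\le K}-\cQ_{\le K/2})+O(K^{-1+C\theta}).
\]
Hence, up to an error of norm $K^{-1/2}$,
\[
\cL^{(K)}=\cL_0+\cL_{V_{\le K/2}+V^\sharp}+\mathcal Y_K-i\cV_K(1-\cQ_{\le K/2}).
\]
As in Lemma \ref{coeff}, but without the integration by parts, $\cV_K$ has strength $\lessapprox(M_3M_4/M_1)^{1/2}$. By Lemma \ref{conc}(c), each modulation of a dyadic piece has squared Hilbert--Schmidt norm $\lessapprox1/M_1$. Thus
\begin{equation}\label{gauge}
[\cV_K]+\la\cV_K\ra\lessapprox1,\qquad|\cV_K|\le K^\theta,\qquad[\cV_K-\cV_{K/2}]\lessapprox K^{-\theta/2}.
\end{equation}

\medskip\noindent\textbf{Step 2: a Birkhoff normal form.}
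Call a monomial \emph{resonant} if $|\omega(\vec n)|\le\max(M_1,W_0)$. Let $G^\res$ be the resonant part of $G$, and let $\partial^{-1}G$ be the non-resonant solution of $\{H_0,\partial^{-1}G\}=G-G^\res$.

For Hamiltonians in the modes $\le K$ and for $M_0\in\{1,K\}$, define classes by bounds on the strength:
\[
\mathcal C_1(M_0):\ s\lessapprox\frac{M_{\min}^{1/2}}{\max(M_1,M_0)},\qquad\mathcal C_j(M_0):\ s\lessapprox\frac{W_0^{-(j-2)/4}}{\max(M_1,M_0)}\quad(j\ge2).
\]
Here $M_{\min}$ is the smallest frequency. We have $V_{\le K}\in\mathcal C_1(1)$, while $V^\sharp$ and $\cV_K/K$ lie in $\mathcal C_1(K)$.

We claim that if $G\in\mathcal C_i(M_0)$ and $G'\in\mathcal C_j(M_0')$, then
\begin{equation}\label{closed}
\{\partial^{-1}G,G'\}\in\mathcal C_{i+j}(\max(M_0,M_0')).
\end{equation}
By \eqref{LG}, the bracket is a sum of terms in which legs $k_1,\dots,k_r$ are contracted, with $r\ge1$. Its strength is at most a constant times
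\begin{equation}\label{bracket}
\sum_{k_1,\dots,k_r}\frac{1}{|k_2\cdots k_r|}\,\frac{|k_1|\,s_G\,s_{G'}}{\max(|k_1^2-E|,|k_1|,W_0)},
\end{equation}
where $E$ depends on the sign of $k_1$ but not on $|k_1|$. Let $e$ be the number of the indices $i,j$ that are at least $2$. In the bound for $s_Gs_{G'}$, keep the larger denominator, and replace the other one and each $M_{\min}$ by $|k_1|$. Then \eqref{closed} follows from
\[
\sum_{k\le K}\frac{k^{1-e/2}}{\max(|k^2-E|,k,W_0)}\lessapprox W_0^{-e/4}.
\]

We also need a refinement when $i=j=1$ and one factor is in $\mathcal C_1(K)$. Let $\ell$ be the smallest uncontracted frequency. Then $M_{\min}M'_{\min}\le\ell|k_1|$. So the terms in which the \emph{other} factor has a leg $\gtrsim L$ have total strength
\begin{equation}\label{refined}
\lessapprox K^{-1}(\ell/L)^{1/2}.
\end{equation}

Now apply the usual Birkhoff recursion with a formal parameter $\lambda$. It gives $S=\sum_{j\le j_*}\lambda^jS_j$ such that
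\[
e^{\cL_S}\big(H_0+\lambda(V_{\le K/2}+V^\sharp)\big)=H_0+\sum_{j\le j_*}\lambda^jR_j\pmod{\lambda^{j_*+1}}.
\]
Here $S_j=\partial^{-1}G_j$ and $R_j=G_j^\res$, with
\[
G_1=V_{\le K/2}+V^\sharp,\qquad G_2=\tfrac12\{S_1,G_1+G_1^\res\}.
\]
Each $G_j$ is a combination of iterated brackets of the earlier $S_i$, applied to $G_1$ or to some $G_i-G_i^\res$. Primes will denote the same objects for $V_{\le K/2}$.

By \eqref{closed}, we have $G_j,G_j'\in\mathcal C_j(1)$ and $G_j-G_j'\in\mathcal C_j(K)$. By \eqref{op1}, $|\cL_{\partial^{-1}G}|$ is $\lessapprox$ the largest strength of a non-resonant monomial of $G$, and such a monomial has $M_1^2\gtrsim W_0$. Using \eqref{op1} also for the $R_j$, we obtain
\begin{equation}\label{NFbounds}
\begin{gathered}
|\cL_{S_j}|\lessapprox W_0^{-j/4},\qquad|\cL_{S_j-S_j'}|\lessapprox K^{-1/2},\qquad[\cL_{R_1}]+\la\cL_{R_1}\ra\lessapprox W_0,\\
|\cL_{R_j}|\lessapprox W_0^{1-(j-2)/4},\qquad|\cL_{R_j-R_j'}|\lessapprox W_0^{-(j-2)/4}\qquad(j\ge2).
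\end{gathered}
\end{equation}

Let $\mathcal U$ and $\widetilde{\mathcal U}$ be the Taylor polynomials of degree $j_*$ in $\lambda$ of $e^{-\cL_S}$ and $e^{\cL_{S'}}$, evaluated at $\lambda=1$. Both are $1+O(K^{-\delta/5})$. By \eqref{NFbounds}, the formal conjugation identities hold for them with errors $O(K^{-1})$.

They commute with $\mathcal Y_K$ and $\mathcal Y_{K/2}$ up to $O(K^{-\delta/5})$. Indeed, the diagonal terms have norm $\lessapprox1$. The relevant terms of $\cL_{V^\flat}$ have norm $\lessapprox K^w$. They meet only the monomials of $S_j$ with a leg $\gtrsim K^{1-\theta}$, whose Liouville operator has norm $\lessapprox K^{-(1-\theta)/2}$.

Finally, we may conjugate the gauge term with $S'$ in place of $S$, and $\cL_{S'}$ commutes with $\cQ_{\le K/2}$. By \eqref{closed}, the effect is to replace $\cV_K$ by $\cV_K+\{S_1',\cV_K\}$, up to $O(K^{-\delta/5})$. The added multiplication operator has norm $\lessapprox1$.

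To summarize, with errors of norm $O(K^{-\delta/5})$,
\begin{equation}\label{conj}
\cL^{(K)}\mathcal U=\mathcal U\cL_+,\qquad\cL_-\widetilde{\mathcal U}=\widetilde{\mathcal U}\cL^{(K/2)},
\end{equation}
where $\cL_\pm=\cL_0+X_\pm$, $X_\pm=\cL_{G_\pm}+B_\pm$, and
\[
G_+=(V_{\le K/2}+V^\sharp)^\res+V^\flat_{>K},\qquad G_-=V_{\le K/2}^\res+V^\flat_{>K/2}.
\]
The operators $B_\pm$ collect the terms of order $j\ge2$, the diagonal terms and the gauge terms. By \eqref{gauge}, \eqref{NFbounds} and Lemma \ref{far},
\begin{equation}\label{Xpm}
|B_\pm|\lesssim K^\theta,\qquad[X_\pm]+\la X_\pm\ra\le K^{2\delta}.
\end{equation}

\medskip\noindent\textbf{Step 3: the difference $X_+-X_-$.}
If a resonant monomial has $M_1>K/2$ and $M_3\le K^\theta$, then its two largest legs are opposite. Indeed, otherwise $|\omega|\ge2M_1-CK^{2\theta}$. So $M_3>K^\theta$ on the support of $(V^\sharp)^\res$. Write
\[
G_+-G_-=D+F,\qquad D=\chi(1-\varphi)V_K^\res,\qquad F=(1-\chi)(V^\sharp)^\res .
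\]
By Lemma \ref{far}, $\cL_F$ is negligible.

Let $Z_1$ be the diagonal quadratic part of $\cL_{R_2-R_2'}$. We claim that $B_+-B_--Z_1+\mathcal D_K$ is negligible. The terms $R_j-R_j'$ with $j\ge3$ are covered by \eqref{NFbounds}. The Hamiltonian $R_2-R_2'$ has strength $\lessapprox1/K$, and we divide it as follows.
\begin{itemize}
\item Its off-diagonal quadratic monomials are resonant only if $M_1\le W_0$. They contribute a norm $\lessapprox W_0/K$.
\item The monomials with $M_3>K^{\theta/2}$ contribute $[\,\cdot\,]\lessapprox K^{-\theta/4}$, by \eqref{op1}.
\item Consider a monomial of degree at least $4$ with $M_3\le K^{\theta/2}$. If the partner of $V^\sharp$ in the bracket had no leg above $K^\theta$, all the legs of $V^\sharp$ above $K^\theta$ would be uncontracted. By resonance they would be two opposite legs, which the definition of $V^\sharp$ excludes. So \eqref{refined} applies with $L=K^\theta$, and the norm is $\lessapprox K^{-\theta/4}$.
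\end{itemize}

The difference $\cV_K-\cV_{K/2}$ is negligible by \eqref{gauge}. In $\{S_1',\cV_K-\cV_{K/2}\}$, the monomials with a leg above $K^{\theta/2}$ have $\la\,\cdot\,\ra\lessapprox K^{-\theta/4}$ by Lemma \ref{conc}(a). In the others a leg $\gtrsim K^\theta$ has been contracted, so their strength is $\lessapprox K^{-\theta/4}$ by \eqref{refined}. This proves the claim.

\medskip\noindent\textbf{Step 4: removal of $D$.}
Let $\cS=\sum_m\cL_D^m/(im)$, so that $[\cL_0,\cS]=-\cL_D$. This is the Liouville operator of a Hamiltonian. Its modulations satisfy $K^w\lesssim|m|\le K$. By Lemma \ref{far}, its part with $|m|\sim W$ has norm $\lessapprox W^{-1/2}$, and $\sum_m|\cS^m|\lessapprox1$. Hence $|\cS|\lessapprox K^{-w/2}$, and for every $X$
\begin{equation}\label{XS}
|(X\cS)^{\le W}|\lessapprox[X]\big(1+(W/K^w)^{1/2}\big),\qquad\la X\cS\ra\lessapprox\la X\ra .
\end{equation}
The same bounds hold for $\cS X$.

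Let $G=(G_++G_-)/2$. The products of $\cS$ with $B_\pm$ and with $\cL_F$ are negligible. So is $\cL_D\cS+\cS\cL_D=-[\cL_0,\cS^2]$: use the bound $W|\cS|^2$ for $W\le K^w$, and \eqref{XS} for $W>K^w$. Therefore, up to negligible terms,
\begin{equation}\label{residual}
\cL_+(1+\cS)-(1+\cS)\cL_-=[\cL_G,\cS]+Z_1-\mathcal D_K .
\end{equation}

We show that the right side is negligible. The commutator is the Liouville operator of a bracket with $r\ge1$ contracted legs. In the next two cases, $\lesssim$ allows a factor $K^{C\theta}$. With this convention all legs are $\lesssim K$, the legs of $D$ are $\gtrsim K$, and all modulations are $\lesssim K$. If $\ell$ is the smallest uncontracted frequency, then $s_Gs_D\lesssim\ell^{1/2}K^{-3/2}$.

\emph{Case $r\ge2$.} By \eqref{LG}, the contracted legs $\bk$ carry the factor $\omega(\bk)$. By Lemma \ref{conc}(b), $|E|\,\mathbf P(\omega(\bk)=E)\lesssim1$. Summing over the modulation of $D$, we find that the bracket has strength $\lesssim\ell^{1/2}K^{-3/2}$. By \eqref{op1}, its terms of degree at least $4$ have $[\,\cdot\,]\lesssim K^{-1/2}$. So do its off-diagonal quadratic terms, which have norm $\lesssim1$ and modulation $\gtrsim K$. Call $Z_2$ the remaining diagonal part.

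\emph{Case $r=1$.} By \eqref{XS}, it suffices to bound $\la\,\cdot\,\ra$. Let $\mathbf a$ and $\mathbf b$ be the five remaining legs of $D$ and of $G$. Only $\lesssim1$ values of the contracted leg contribute, so
\[
s^2\lesssim\frac\ell K\,\Upsilon(\omega(\mathbf a)),\qquad\Upsilon(E)=\sum_k|E+\omega(k)|^{-2}.
\]
The sum is over $|k|\gtrsim K$ with $(K/2)^w\le|E+\omega(k)|\le K$. Thus $\sum_{E\in I}\Upsilon(E)\lesssim K^{-w}(1+|I|/K)$ for every interval $I$.

We apply \eqref{HS}. One side contains three legs of $\mathbf a$, and its probability is $\lesssim K^{-2}$. If $|E|\le2|m|$, which covers the case of an empty side, we obtain the bound $K^{-w}$. Suppose that $|E|>2|m|$. If both sides have at least two legs, Lemma \ref{conc}(b) shows that $E^2$ times the probability is $\lesssim K/\ell$. Again the bound is $K^{-w}$.

Finally, suppose that one side is a single leg $p$, so that $E^2/|p|\lesssim K^3$. The legs of $\mathbf a$ other than $p$ have a given energy with probability $\lesssim K^{-2}$. Let $L$ be the largest leg of $\mathbf b$ other than $p$. The energy of these legs of $\mathbf b$ is $O(L^2)$, and it takes each value with probability $\lesssim1/(L\ell)$. So \eqref{HS} is
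\[
\lesssim K^3\cdot\frac\ell K\cdot\frac1{K^2}\cdot\frac1{L\ell}\cdot K^{-w}\Big(1+\frac{L^2}K\Big)\lesssim K^{-w}.
\]
Since $w=C_*\theta$, the terms with $r=1$ are negligible.

\emph{The diagonal terms.} We compute $Z_1$ and $Z_2$ from their matrix elements on $g_n$, using \eqref{LG}. Both have the form \eqref{dnK}, with another weight in place of $\chi^2(1-\varphi^2)$. For $Z_1$ it is the indicator of the non-resonant monomials of $V^\sharp$. For $Z_2$ it is $(1+\chi\varphi)\chi(1-\varphi)$ on the resonant ones. Where $\chi=1$, these weights add up to $1-\varphi^2$.

The monomials of $V^\sharp$ with $\chi<1$ contribute $\lessapprox K^{-\theta/2}$. For the non-resonant ones this follows from \eqref{bracket}, since $s^2\lessapprox K^{-1-\theta/2}$. For the resonant ones it follows from Lemma \ref{far}, on summing $1/|m|$ over the modulations. Hence $|Z_1+Z_2-\mathcal D_K|\lessapprox K^{-\theta/2}$, and \eqref{residual} is negligible.

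\medskip\noindent\textbf{Step 5: removal of negligible terms.}
For negligible $E$ we construct $U$ with
\[
|U|+|\cL_+U-U\cL_-+E|\lesssim K^{-\delta/5}.
\]
By linearity, we may assume that $E$ satisfies the second or third condition in \eqref{negl}. Put $W_1=K^{8\delta}$, and let $[\,\cdot\,]_*$ be the norm $[\,\cdot\,]$ with the supremum restricted to $W\ge W_1$. Define
\[
E_0=E,\qquad U^{(j)}=\sum_{|m|>W_1}\frac{E_j^m}{im},\qquad E_{j+1}=X_+U^{(j)}-U^{(j)}X_- .
\]
For $U=\sum_{j<j_*}U^{(j)}$, we have $\cL_+U-U\cL_-+E=\sum_{j<j_*}E_j^{\le W_1}+E_{j_*}$.

As in \eqref{XS}, a dyadic decomposition in the modulation and \eqref{Xpm} give
\[
|U^{(j)}|\lesssim K^{-4\delta}[E_j]_*,\qquad[E_{j+1}]_*\le K^{-\delta}[E_j]_*,\qquad\la E_{j+1}\ra\le K^{3\delta}\la E_j\ra .
\]
Hence $|U|\lesssim K^{-\delta}$, and $|E_j^{\le W_1}|\le K^{-\delta}$ for $j\ge8$. For $j<8$ we have $|E_j^{\le W_1}|\le K^{30\delta-\theta/5}$. All modulations are $O(K^2)$, so $|E_{j_*}|\lesssim K[E_{j_*}]_*\le K^{-1}$.

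We apply this to the left side of \eqref{residual}. By \eqref{conj}, the operator $1+U_K=\mathcal U(1+\cS+U)\widetilde{\mathcal U}$ proves Proposition \ref{onescale}.\qed

\section{The branching ansatz: proof of Proposition \ref{propB}}\label{trees}

From now on $\gamma>0$ and $\nu\ge N^{\gamma-2}$. Implicit constants may depend on $\gamma$.

\subsection{Trees and Wiener chaos}
Call a set $\bk$ \emph{admissible} if $h_{n\bk}\ne0$ for some $n$. This $n$ is unique, because of the cutoff $\varphi$. Consider finite rooted labelled trees in which each internal vertex, of label $n$, has five children whose labels form a set $\bk$ with $h_{n\bk}\ne0$. Let $\mathcal H$ be the Hilbert space with these trees as orthonormal basis. In the squared norm $\|\cdot\|_\zeta^2$, a tree with $m$ leaves has weight $\zeta^{m-1}$.

On $\mathcal H$, let $\widehat\cA$ attach children $\bk$ to a leaf of label $n$ with coefficient $-ih_{n\bk}$, summed over all leaves and all $\bk$. Define $\widehat\cL_\eff$ like $\cL_\eff$, with $\widehat\cA$ in place of $\cA$ and with the diagonal part summed over the leaves.

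An \emph{antichain} is a set of vertices none of which is an ancestor of another. Call a tree \emph{generic} if, in every antichain, the frequencies are distinct and the only admissible sets are sets of five siblings. Removing five sibling leaves preserves genericity. By induction, a generic tree is determined by the labels of its leaves.

Let $\iota$ send a generic tree to the Wick monomial of its leaves, and every other tree to zero. Then $\|\iota\phi\|_\zeta\le\|\phi\|_\zeta$.

\begin{lemma}\label{embed}
On trees with $m$ leaves, $\cL_\eff\,\iota-\iota\widehat\cL_\eff$ has norm $O(m^C)$.
\end{lemma}

\begin{proof}
Fix a generic tree and a leaf of label $n$. Call $\bk$ bad if attaching it to this leaf destroys genericity. We claim that
\begin{equation}\label{bad}
\sum_{\bk\text{ bad}}h_{n\bk}^2\lesssim m^4 .
\end{equation}
We may assume that $|n|$ is large. Since $h_{n\bk}^2\lesssim|n|^{-3+C\theta}$, it suffices to show that there are $O(m^4|n|^{2+Cw})$ bad sets.

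If a new frequency equals an old one, this follows from \eqref{count}. Otherwise, for some $1\le j\le4$, new labels $k_1,\dots,k_j$ and $5-j$ old labels form an admissible set, with parent $n'$. Fix the old labels and the two modulations.

If $j\le3$, apply \eqref{count} to $(k_1,\dots,k_j,-n')$ and then to the other $5-j$ new labels. If $j=4$, let $p$ be the old label. Then
\[
\omega(k_5)+\omega(n')=\omega(n)+\omega(p)+O(|n|^{Cw}).
\]
The right side is a prescribed number, and it is non-zero because $|p|\ne|n|$. So $k_5$ takes $O(|n|^\eps)$ values, and we apply \eqref{count} to $k_1,\dots,k_4$. This proves \eqref{bad}.

The operator in the lemma has two parts. The first sends a generic tree to the monomials of its bad extensions. These monomials have bounded norm, and each of them arises from at most $\binom{m+4}5$ choices. The second sends a non-generic tree to the monomials of the generic trees of which it is a bad extension; there are at most $m$ of these. Both parts are bounded by \eqref{bad} and the Cauchy--Schwarz inequality.
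\end{proof}

\subsection{The branching rates}
On $(0,\infty)^5$, define
\[
\Lambda(d\xi)=c_\Lambda\,v(1,\xi)^2\,\delta_0(Q(\xi)-1)\,d\xi .
\]
By Lemma \ref{coeff}, a dyadic box has mass $\lesssim M_1^{\gamma-4}M_6$, where the $M_i$ are the ordered entries of $(1,\xi)$. So $\Lambda$ is finite and has finite second moments. Its support contains $(1,y,y,y,y)$ for every $y>0$, because the integrand defining $v$ is then non-negative.

The measure $v(k_0,k)^2\delta_0(Q(k)-k_0^2)\,dk_0\,dk$ is homogeneous of degree $\gamma-3$. For each $i$ it has a symmetry that exchanges $k_0$ and $k_i$. Multiply it by $k_i^2k_0^{1-\gamma}$. The result is invariant under dilations, so its mass per unit of $\log k_0$ equals its mass per unit of $\log k_i$. This gives the reversibility relation
\begin{equation}\label{reversible}
\int\xi_i^2\,d\Lambda=\int\xi_i^{1-\gamma}\,d\Lambda .
\end{equation}

For real $n\in[1,N]$, set
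\[
\Lambda_n=\chi(n,n\xi)^2\,\mathbf 1_{\max n\xi_i\le N}\,\Lambda,\qquad\Gamma_n=n^\gamma|\Lambda_n|,\qquad z_n=\tfrac12\Gamma_n+\nu n^2-i\bar d_n .
\]
We put $z_{-n}=\overline{z_n}$ and $z_\bk=\sum z_{k_i}$, and identify $n\xi$ with the labels $(n\xi_1,n\xi_2,n\xi_3,-n\xi_4,-n\xi_5)$. For large $n$ we have
\begin{equation}\label{rate}
\operatorname{Re}z_n\gtrsim n^\gamma .
\end{equation}
This comes from $\Gamma_n$ if $n\le N/2$, and from $\nu n^2$ otherwise.

Call a function of $n$ \emph{regular} if $|f|+n|\partial_nf|\lesssim n^{Cw}$. By \eqref{shift} and the last assertion of Lemma \ref{circle}, $z_n$ is regular. For the same reason, so are integrals against $\Lambda_n$ of regular functions of $(n,n\xi)$. For the appropriate numerical constant $c_\Lambda>0$, Lemma \ref{circle} and \eqref{count} give, for regular $\Phi$,
\begin{equation}\label{equi}
\sum_{\omega(\bk)=n^2+m}h_{n\bk}^2\Phi(\bk)=\frac{n^\gamma}{2\pi}\mathfrak S(n^2+m)\int\varphi_0(m/W)^2\,\Phi(n\xi)\,d\Lambda_n+O(n^{-c}).
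\end{equation}
Here $W=\max(n,n\xi_1,\dots,n\xi_5)^w$, the constant $c$ is absolute, and only $|m|\le2n^{2w}$ contribute.

\subsection{The ansatz}
Define $\phi_n(t)\in\mathcal H$, tree by tree, through
\begin{equation}\label{ansatz}
e^{i\omega(n)t}\phi_n(t)=e^{-z_nt}\,\bullet_n-i\sum_\bk h_{n\bk}\int_0^te^{-z_n(t-s)}e^{i\omega(n)s}\,\big[\phi_{k_1}(s),\dots,\phi_{k_5}(s)\big]_n\,ds .
\end{equation}
Here $\bullet_n$ is the tree with one vertex, and the bracket attaches five trees to a new root of label $n$. Thus $\phi_n$ solves $\partial_t\phi=\widehat\cL_\eff\phi$ with $\widehat\cA^*$ replaced by the sum of $\Gamma_{|k|}/2$ over the leaves. The error of this replacement at a leaf of label $n$ is
\[
\epsilon_n(t)=\tfrac12\Gamma_{|n|}e^{-z_nt}-\int_0^te^{-z_n(t-s)}\sum_\bk h_{n\bk}^2\,e^{-i(\omega(\bk)-\omega(n))s}e^{-z_\bk s}\,ds .
\]
More precisely, define $\phi_n^\lambda$ by \eqref{ansatz}, with the coefficient of $\bullet_n$ changed to $e^{-z_nt}+\lambda\epsilon_n(t)$ for every label. Then
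\begin{equation}\label{derivative}
(\widehat\cL_\eff-\partial_t)\phi_n=\partial_\lambda\phi_n^\lambda\big|_{\lambda=0}.
\end{equation}

For kernels on $[0,T]^2$ with $T\le1$, write $\preceq$ for the positive definite order. Write $f\otimes\bar f$ for the kernel $f(t)\overline{f(t')}$, and put $e_n(t)=n^{2\gamma}(1+n^wt)^{-2}$.

\begin{lemma}\label{leaf}
For $n>0$ we have $\epsilon_n\otimes\bar\epsilon_n\preceq\mathcal E_n+\mathcal R_n$, where both kernels are positive definite, $\mathcal R_n=O(n^{-c})$, $\mathcal E_n$ is regular, and $\mathcal E_n(t,t)\lesssim1+e_n(t)$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the inverse Fourier transform of $\varphi_0^2$. It is an even Schwartz function of integral $1$. Put $\Theta_W(s)=W\Theta(Ws)$. By \eqref{equi} and Poisson summation, the sum over $\bk$ in $\epsilon_n$ equals
\[
n^\gamma\sum_{r\in\mathbb Q}c_re^{2\pi irn^2}\int\Theta_W(s-2\pi r)\,e^{-z_{n\xi}s}\,d\Lambda_n+O(n^{-c}).
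\]
Accordingly $\epsilon_n=\epsilon_{n,0}+\sum_{r\ne0}c_re^{2\pi irn^2}\epsilon_{n,r}+O(n^{-c})$, where $\epsilon_{n,0}$ includes the term $\frac12\Gamma_ne^{-z_nt}$. The functions $(1+|r|)^3\epsilon_{n,r}$ are regular, uniformly in $r$.

Since $\int_0^\infty\Theta=\frac12$, we have $|\epsilon_{n,0}|\lesssim n^\gamma(1+n^wt)^{-1}+n^{C\theta-w}$. One child has frequency at least $n/2$, so \eqref{rate} gives $|\epsilon_{n,r}|\lesssim b_r:=n^\gamma(1+n^\gamma|r|)^{-3}$. By \eqref{singular}, $\sum_{r\ne0}|c_r|b_r\lesssim1$. By the Cauchy--Schwarz inequality we may therefore take
\[
\mathcal E_n=C\,\epsilon_{n,0}\otimes\bar\epsilon_{n,0}+C\sum_{r\ne0}|c_r|\,b_r^{-1}\,\epsilon_{n,r}\otimes\bar\epsilon_{n,r}.\qedhere
\]
\end{proof}

\subsection{Explosion}
For $\Psi:[0,\infty)\to[0,2]$, define
\[
\cM\Psi(n,t)=e^{-2\operatorname{Re}z_nt}+\int_0^te^{-2\operatorname{Re}z_n(t-s)}\,n^\gamma\!\int\prod_{i=1}^5\Psi\big((n\xi_i)^\gamma s\big)\,d\Lambda_n\,ds .
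\]
This is an expected payoff for a particle that is killed at rate $2\nu n^2$ and splits at rate $\Gamma_n$. The payoff is $1$ if nothing happens before time $t$, and $0$ if the particle is killed. If it splits with time $s$ remaining, the payoff is the product.

\begin{lemma}\label{super}
For every $\eps>0$ there are $\eps_1,T>0$ and a Lipschitz function $\Psi$, with $\Psi\le\eps$ near infinity, such that
\[
\cM\Psi(n,t)\le\Psi(n^\gamma t)-\eps_1\qquad(1\le n\le N,\ 0\le t\le T).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the cascade is supercritical.} Write $\E_\Lambda$ for the normalized integral. On $\{Q=1\}$ we have $\sum\min(1,\xi_i^2)>1$. In particular $m_2:=\E_\Lambda\sum\xi_i^2>1$.

Let $p_0(y)=(y^2-y^{1-\gamma})_+$. By \eqref{reversible}, $\E_\Lambda\sum p_0(\xi_iy)\ge m_2p_0(y)$. The left side is positive at $y=1$. Hence it exceeds $p_0(y)+cy^2$ for all $y\ge1$.

Let $p=\min(1,p_0/Y)$ with $Y$ large. We claim that, for some $c_1\in(0,1)$,
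\begin{equation}\label{sub}
\E_\Lambda\sum_ip(\xi_iy)\ge p(y)+c_1\qquad(y\ge1).
\end{equation}
For $y\le Y^{1/4}$, truncating $p_0$ at $Y$ costs at most $y^2\E_\Lambda\sum\xi_i^2\mathbf 1_{\xi_i\ge Y^{1/4}}\le cy^2/2$. For $y\ge Y^{1/4}$, we have $p(\xi y)\ge(1-o(1))\min(1,\xi^2)p(y)$ as $Y\to\infty$, locally uniformly in $\xi>0$. This proves \eqref{sub}.

The function $p$ is uniformly continuous in $\log y$. So for some large $R$, \eqref{sub} still holds with $c_1/2$ if, on its left side, we restrict to $\xi\in[1/R,R]^5$ and replace $y$ by $(1-1/R)y$.

\emph{Step 2: a first supersolution.} Put $x=n^\gamma t$ and $x_0=1/(12|\Lambda|)$. Define
\[
\Psi(x)=1+\eta-\eta'p(y),\qquad y=(x/x_1)^{1/\gamma}.
\]
We choose in order $x_1$ large, $R'\ge R$ large, $\eta'$ small, $\eta\ll\eta'$, and $T$ small. Let $p_i$ be the value of $p$ at the $i$-th child. The payoff of a splitting is at most $1+6\eta-\eta'(1-C\eta')\sum p_i$.

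If $x\le x_0$, a splitting has probability at most $1/12$. So $\cM\Psi\le1+\eta/2=\Psi-\eta/2$.

If $x>x_0$, then $n$ is large because $T$ is small. Thus \eqref{rate} holds, and $\chi=1$ for $\xi\in[1/R',R']^5$. There are three cases.
\begin{itemize}
\item Let $x\ge x_1$ and $n\le N/R'$. With probability close to $1$, the particle is killed or splits within a small fraction of the time $t$. By Step 1, $\cM\Psi\le1+6\eta-\eta'(p(y)+c_1/4)$.
\item Let $x_0<x<x_1$ and $n\le N/R'$. Recall that $\Lambda$ has unbounded support. So with probability at least $c_2(x_1)>0$, the particle is killed or has a child with $p_i=1$. Thus $\cM\Psi\le1+6\eta-c_2\eta'/2$.
\item Let $n>N/R'$. Then $\nu n^2\ge n^\gamma/R'^2$, so the particle is killed with probability at least $c_3(R')>0$. Thus $\cM\Psi\le(1+6\eta)(1-c_3)$.
\end{itemize}
In each case $\cM\Psi\le\Psi-\eta$.

\emph{Step 3: lowering it at infinity.} Suppose that $\Psi$ is a strict supersolution equal to $\kappa\in(0,1)$ near infinity. By \eqref{rate}, $\cM\Psi\le\kappa^5+o(1)$ as $x\to\infty$. Since $\cM$ is monotone, we may lower $\Psi$ to $\kappa^2$ far out and keep a strict supersolution. We start from $\kappa=1+\eta-\eta'$ and repeat this finitely many times.
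\end{proof}

\subsection{The norm of the ansatz}

\begin{lemma}\label{domination}
Let $\Psi$ be as in Lemma \ref{super}. There are $\zeta>1$ and $\lambda_0,T>0$ such that
\[
\|\phi_n^\lambda(t)\|_\zeta^2\le\Psi(n^\gamma t)+e_n(t)+Cn^{-c}\qquad(|\lambda|\le\lambda_0,\ t\le T).
\]
\end{lemma}

\begin{proof}
Let $\mathcal K_n(t,t')$ be the Gram kernel of $e^{i\omega(n)t}\phi_n^\lambda(t)$ for the norm $\|\cdot\|_\zeta$. Let $I_n$ be the operator $f\mapsto\int_0^te^{-z_n(t-s)}f(s)\,ds$, and put $l_n=e^{-z_nt}+\lambda\epsilon_n$. By \eqref{ansatz} and orthogonality,
\[
\mathcal K_n=l_n\otimes\bar l_n+\zeta^4I_n\Xi_nI_n^*,\qquad\Xi_n(s,s')=\sum_\bk h_{n\bk}^2\,e^{-i(\omega(\bk)-\omega(n))(s-s')}\prod_i\mathcal K_{k_i}(s,s').
\]
For $n>0$, define
\begin{align*}
F_n(s)&=(1+CT)\,n^\gamma\int\prod_i\Psi\big((n\xi_i)^\gamma s\big)\,d\Lambda_n+C+Cn^{C\gamma}(1+n^{w/2}s)^{-2},\\
\cG_n&=(1+\lambda_0)\,e^{-z_nt}\otimes\overline{e^{-z_nt}}+2\lambda_0\mathcal E_n+\zeta^4I_nF_nI_n^* ,
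\end{align*}
and put $\cG_{-n}=\overline{\cG_n}$, $\mathcal R_{-n}=\overline{\mathcal R_n}$. The kernel $\cG_n$ is positive definite and regular. If $T$ is small, its regularity constants do not depend on the constants chosen in $F_n$. By Lemmas \ref{leaf} and \ref{super}, if $\zeta-1$, $\lambda_0$ and $T$ are small,
\begin{equation}\label{diag}
\begin{split}
\cG_n(t,t)&\le(1+\lambda_0)(1+CT)\zeta^4\cM\Psi(n,t)+C\lambda_0(1+e_n(t))+CT^{1/2}\\
&\le\Psi(n^\gamma t)+e_n(t).
\end{split}
\end{equation}

It remains to show that $\mathcal K_n\preceq\cG_n+\mathcal R_n$. We restrict to trees of bounded depth and argue by induction on the depth. The term $l_n\otimes\bar l_n$ is covered by Lemma \ref{leaf}. So it suffices to prove that $\Xi_n\preceq F_n$ as operators on $L^2(0,T)$.

By the Schur product theorem, we may replace each $\mathcal K_{k_i}$ by $\cG_{k_i}+\mathcal R_{k_i}$. The terms containing some $\mathcal R_{k_i}$ contribute $O(n^{Cw-c/2})=O(1)$. Let $\cG_\bk=\prod\cG_{k_i}$. For $\|y\|_{L^2(0,T)}=1$, put
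\[
\Phi_\bk(m)=\iint e^{-im(s-s')}\cG_\bk(s,s')\,y(s)\overline{y(s')}\,ds\,ds'\ge0 .
\]
By \eqref{equi} and the positivity of $\mathfrak S$,
\[
\sum_\bk h_{n\bk}^2\,\Phi_\bk(\omega(\bk)-n^2)\le\frac{n^\gamma}{2\pi}\int\sum_{m\in\Z}\mathfrak S(n^2+m)\,\Phi_{n\xi}(m)\,d\Lambda_n+O(1).
\]
Expand $\mathfrak S$, taking $|r|\le1/2$. Parseval's identity gives
\[
\frac1{2\pi}\sum_me^{2\pi irm}\Phi_\bk(m)=\int\cG_\bk(s+2\pi r,s)\,y(s+2\pi r)\overline{y(s)}\,ds .
\]
This vanishes unless $2\pi|r|\le T$. By positive definiteness, it is at most $\int\cG_\bk(s,s)|y(s)|^2ds$ in modulus. By \eqref{singular}, the sum over $r$ costs a factor $1+CT$. Together with \eqref{diag}, this gives $\Xi_n\preceq F_n$ and closes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propB}]
Apply Lemmas \ref{super} and \ref{domination} with $\eps=1$, and call $\zeta_1$ the resulting weight. By \eqref{derivative} and Cauchy's estimate in $\lambda$,
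\[
\|\phi_n(t)\|_{\zeta_1}+\|(\partial_t-\widehat\cL_\eff)\phi_n(t)\|_{\zeta_1}\lesssim1+n^\gamma(1+n^wt)^{-1}\qquad(t\le T).
\]
Put $f_n=\iota\phi_n$ and $\zeta=\zeta_1^{1/2}$. By Lemma \ref{embed}, the same bound holds for $\|(\partial_t-\cL_\eff)f_n\|_\zeta$. Integrating in time gives the first assertion.

Now apply the two lemmas with an arbitrary $\eps$. Take $t=C_\eps n^{-\gamma}$ with $C_\eps$ large. Then $e_n(t)\to0$ as $n\to\infty$, so $\|\phi_n(t)\|_1^2\le2\eps$ for large $n$. Therefore
\[
\|f_n(t)\|_\zeta^2\le\|\phi_n(t)\|_1\,\|\phi_n(t)\|_{\zeta_1}\le C\eps^{1/2},
\]
with $C$ independent of $\eps$. This is the second assertion.
\end{proof}

\end{document}
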